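# Almost-Polynomial NP-Hardness of Approximating Edge-Disjoint Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Edge-Disjoint Paths problem (EDP), the input is an undirected $n$-vertex graph with a set of demand pairs, and as many pairs as possible must be joined by paths that share no edge. Chuzhoy and Li gave a polylogarithmic approximation when every edge may carry two paths. Without congestion, the known super-constant hardness results all need assumptions stronger than $\mathsf P\ne\mathsf{NP}$.

We show that EDP is NP-hard to approximate within a factor of $n^{\Omega(1/\log\log n)}$, even in brick-wall graphs. The same holds for Node-Disjoint Paths in square grids. The reduction is deterministic and many-one. The factor exceeds the bound $n^{\Omega(1/(\log\log n)^2)}$ that Chuzhoy, Kim and Nimavat obtained by assuming that NP has no subexponential algorithms. Under their assumption, we obtain $n^{\Omega(1/\log\log\log n)}$.

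## 1 Introduction

An instance of the Edge-Disjoint Paths problem (EDP) consists of an undirected $n$-vertex graph and a set of source-sink pairs, called demand pairs. We wish to connect the largest possible number of the pairs by edge-disjoint paths, and we denote this number by $\mathsf{OPT}$. In the Node-Disjoint Paths problem (NDP), the paths may not share vertices.

Both problems are solvable in polynomial time for a fixed number of pairs [RS95]. In general, EDP has an $O(\sqrt n)$-approximation [CKS06], and its multicommodity flow relaxation has integrality gap $\Omega(\sqrt n)$ [GVY97]. A little congestion helps a great deal. Following Andrews [And10] and Chuzhoy [Chu12], Chuzhoy and Li [CL12] obtained a polylogarithmic approximation with congestion 2. They named the approximability of EDP itself as a central open problem, and singled out brick-wall graphs as a basic unresolved case.

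Three results mark the progress on lower bounds.

- Andrews et al. [ACG+10] proved hardness $\log^{1/2-\epsilon}n$, assuming that NP has no randomized quasi-polynomial algorithms.
- Chuzhoy, Kim and Nimavat [CKN17] proved hardness $2^{\Omega(\sqrt{\log n})}$, assuming $\mathsf{NP}\not\subseteq\mathsf{DTIME}(n^{O(\log n)})$.
- In the work closest to ours, the same authors [CKN18] treated NDP in grids and EDP in walls. They proved hardness $2^{\Omega(\log^{1-\epsilon}n)}$ if NP has no quasi-polynomial algorithms, and $n^{\Omega(1/(\log\log n)^2)}$ if NP needs time $2^{n^\delta}$ for some $\delta>0$.

All of these reductions take super-polynomial time. To our knowledge, only constant factors had been excluded under $\mathsf P\neq\mathsf{NP}$. For the approach of [CKN18] there is a clear obstacle. It starts from a one-round two-prover game, and games of polynomial size are known only with inverse-polylogarithmic error [MR10, DS14].

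**Our results.** We show that an almost-polynomial gap between congestion 1 and congestion 2 follows from $\mathsf P\ne\mathsf{NP}$ alone.

**Theorem 1.** *There is a constant $c>0$ such that EDP in walls and NDP in square grids are NP-hard to approximate within a factor of $n^{c/\log\log n}$.*

**Theorem 2.** *There is a constant $c>0$ such that neither problem has a polynomial-time $n^{c/\log\log\log n}$-approximation, unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{n^\delta})$ for every $\delta>0$.*

Both theorems apply even to algorithms that only estimate $\mathsf{OPT}$. We do not reach NP-hardness for a fixed power $n^\epsilon$.

We next describe the proof and its sources. In [CKN18], every question-answer pair of a prover is represented by a group of nearby terminals. Few paths can pass through such a group. So a routing yields a drawing with few crossings, and hence a partition of the groups into small pieces. In a yes-instance, many honest strategies are routed together, so that all groups are used. We take both ideas from that paper.

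Our main observation is that groups can be nested, and that nested groups simulate a two-prover game with *many rounds*. The sources carry the decision tree of one prover, and the sinks carry that of the other. Many rounds allow a much smaller error at polynomial size.

In round $i$, one prover evaluates a polynomial at a random point. The other prover receives a random surface through that point. The restriction of the polynomial to the surface is too long to send. It is therefore re-encoded as a polynomial whose degree is roughly the square root of the previous degree, and the provers exchange roles. After $O(\log\log n)$ rounds the degree is constant, and the restriction can be sent. This number of rounds determines the exponent in Theorem 1.

The recursive degree reduction comes from the low-error PCPs of Dinur et al. [DFKRS11] and of Dinur, Harsha and Kindler [DHK15], which query many separate tables. As in [DHK15], we must keep the losses of list decoding from compounding over the rounds. To make the honest strategies cover all answers, we mask each polynomial with a random one. This is the standard zero-knowledge device, which Feige and Kilian [FK98] used for a similar covering purpose.

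**Organization.** Section 2 collects the tools. Section 3 states the guarantee of the reduction and derives Theorems 1 and 2. Section 4 defines the demand pairs. Section 5 places them in a grid and analyzes yes-instances, and Section 6 analyzes no-instances. The Appendix contains two deferred proofs and a table of parameters.

## 2 Preliminaries

Logarithms are binary. A vertex may belong to several demand pairs, and node-disjoint paths must also have distinct endpoints. The degree of a polynomial means its total degree, unless stated otherwise.

**Grids and Walls.** A *rectangle* is a sub-grid on consecutive rows and columns. A *wall*, or brick-wall graph, is obtained from a grid with an even number of columns by deleting the vertical edge between $(a,b)$ and $(a+1,b)$ whenever $a+b$ is odd. Contracting all edges between $(a,2j-1)$ and $(a,2j)$ turns the wall into a grid of half the width.

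**Claim 1.** *In a grid with at least $\max\{j,2\}$ rows, any $j$ vertices of the top row can be joined to any $j$ vertices of the bottom row by node-disjoint paths that preserve the left-to-right order.*

*Proof.* A set of fewer than $j$ vertices misses some row, the column of some chosen top vertex, and the column of some chosen bottom vertex. So it does not separate the two sets. Menger's theorem gives the paths, and planarity forces the order. ∎

**Planar Separators.** We use the following edge separator theorem.

**Theorem 3** ([GM90]). *Let a planar graph have nonnegative vertex weights, none exceeding $2/3$ of the total. One can delete $O\big(\sqrt{\sum_v\deg(v)^2}\big)$ edges so that every remaining component has at most $2/3$ of the total weight.*

**Conjunctions.** A *conjunction of length $\ell$* is a list of $\ell$ pairs, each consisting of a Boolean variable and a required value. Variables may repeat. For a multiset $\Psi$ of conjunctions, $\mathrm{val}(\Psi)$ is the largest fraction satisfied by one assignment. The next theorem is a standard consequence of [ST00] and [AFWZ95]; see Appendix A.

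**Theorem 4.** *Fix a constant $A$. Given a 3SAT formula $\varphi$ of size $N$ and a sufficiently large integer $g$, one can construct, in deterministic time $(Ng)^{O(1)}$, a multiset $\Psi$ of conjunctions of a common length $\ell=O(\log g)$ on $N^{O(1)}$ variables. If $\varphi$ is satisfiable then $\mathrm{val}(\Psi)\ge1/g$, and otherwise $\mathrm{val}(\Psi)\le g^{-A}$.*

**The Low-Degree Test.** Let $\mathbb F$ be a field of prime order $q$. We need only a weak form of the theorem of Arora and Sudan.

**Theorem 5** ([AS03]). *There is a constant $c_0\geq 1$ with the following property. Let $f:\mathbb F^m\to\mathbb F$, and assign to every line of $\mathbb F^m$ a univariate polynomial of degree at most $d$. Suppose that, for a random line and a random point on it, this polynomial agrees with $f$ with probability at least $\delta$. If $q\ge(2md/\delta)^{c_0}$, then some polynomial of degree at most $d$ agrees with $f$ on at least a $\delta^{c_0}/c_0$ fraction of $\mathbb F^m$.*

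We apply it to tables with several values per point. Given $g$, $d$ and $E\subseteq\mathbb F^m\times\mathbb F$, call a pair $(x,v)\in\mathbb F^m\times\mathbb F^m$ *rich for $E$* if some univariate polynomial $U$ of degree at most $d$ satisfies $(x+sv,U(s))\in E$ for at least $g^{-25}q$ values of $s$. The following lemma is proved in Appendix B.

**Lemma 1.** *There is an integer constant $A_0$ such that the following holds for all large $g$, all $q\ge g^{A_0}$, $m\le g$ and $d\le g^3$. Let $E\subseteq\mathbb F^m\times\mathbb F$ contain at most $g^{15}$ pairs $(x,a)$ for each $x$. Then there is a list $\mathcal L$ of at most $g^{A_0}$ polynomials of degree at most $d$, such that at most a $g^{-25}$ fraction of all pairs $(x,v)$ is rich for*
$$E'=E\setminus\{(x,Q(x)):Q\in\mathcal L,\ x\in\mathbb F^m\}.$$

## 3 Reduction Overview

The guarantee of the reduction is as follows.

**Theorem 6.** *Let $\varphi$ be a 3SAT formula of sufficiently large size $N$, and let $g$ be an integer with $2^{\log N/\log\log N}\le g\le2^N$. In deterministic time $g^{O(\log\log N)}$ one can construct an integer $K\ge\max\{g,N\}$, an NDP instance in a square grid, and an EDP instance in a wall. Both instances have at least $K$ vertices, and in both:*

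- *if $\varphi$ is satisfiable, then $\mathsf{OPT}\ge K/(2g)$;*
- *otherwise, $\mathsf{OPT}<K/(2g^2)$.*

*Proof of Theorems 1 and 2.* The instances have $n\le g^{C\log\log N}$ vertices for a constant $C$. The gap therefore exceeds $g\ge n^{1/(C\log\log N)}$.

For Theorem 1, take the smallest allowed $g$. The reduction runs in polynomial time, and $\log\log N\le\log\log n$.

For Theorem 2, fix $0<\delta<1$ and take $g=\lceil2^{N^{\delta/2}}\rceil$. Since $n\ge g$, we have $\log\log N\le2\log\log\log n$ for large $N$. An approximation with $c=1/(2C)$ would then decide 3SAT in time $O(2^{N^\delta})$, for every $\delta$. ∎

It remains to prove Theorem 6. We fix its parameters now. Every quantity polynomial in $\log N$ and $\log g$ is $g^{o(1)}$, and we use this without comment.

Let $A=2A_0+30$, and let $\Psi$ and $\ell$ be given by Theorem 4. Let $q$ be a prime between $g^A$ and $2g^A$, and let $\mathbb F=\mathbb F_q$.

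Set $h_0=\lceil2^{\log N/\log\log N}\rceil\le g$. Let $m_0=O(\log\log N)$ be the least integer such that $h_0^{m_0-2}$ is at least $N$ and at least the number of variables of $\Psi$. We identify the variables with distinct points of $\{0,\dots,h_0-1\}^{m_0-2}\times\{0\}^2\subseteq\mathbb F^{m_0}$. Put
$$h_1=(\ell+1)m_0h_0,\qquad h_{i+1}=2\big\lceil\sqrt{h_i}\,\big\rceil\quad(i\ge1).$$
From $h_1$ on, this sequence decreases until it reaches $6$. Let $L-1$ be the first index at which it does. By induction, $h_i\le9h_1^{2^{1-i}}$ for $i\ge1$. Since $h_1\le N^{O(1)}$, we get $3\le L=O(\log\log N)$.

The remaining dimensions are $m_i=122$ for $1\le i\le L-2$, and $m_{L-1}=6$. Let $\ell_0=\ell$, and $\ell_i=1$ for $i\ge1$. The analysis of no-instances uses the degree bounds
$$d_{L-1}=40,\qquad d_i=\ell_i+h_{i+1}d_{i+1}\quad(0\le i\le L-2).$$
Since $d_i\le2h_{i+1}d_{i+1}$ and $h_1\le g^{1+o(1)}$, all of them are at most $40\cdot18^Lh_1^2\le g^3$.

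Finally, $\mathcal R$ is the space of bivariate polynomials over $\mathbb F$ of degree at most $20$ with zero constant term. Its size is $R=q^{230}$. For $x\in\mathbb F^{m_i}$, we write $y(x)\in\mathbb F^2$ for the last two coordinates of $x$.

## 4 Terminals, Demand Pairs and Clusters

**Questions.** For $0\le i<L$, let $Z_i(t)=t(t-1)\cdots(t-\ell_i+1)$. A *question* $\omega$ consists of a conjunction $p_{-1}\in\Psi$ and, for each $0\le i<L$:

- two vectors $u_i,v_i\in\mathbb F^{m_i}$;
- a pair $p_i=(t_i,s_i)\in\mathbb F^2$ with $Z_i(t_i)\ne0$.

Let $\Omega$ be the set of all questions, with the uniform distribution. Copies of a conjunction in $\Psi$ are treated as distinct.

Let $\gamma_0:\mathbb F\to\mathbb F^{m_0}$ be the curve of degree less than $\ell$ that visits the variables of $p_{-1}$ at $t=0,\dots,\ell-1$. Let $I_0(t)$ be the polynomial of degree less than $\ell$ that takes the required values at these $t$. For $1\le i<L$, define
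$$e_i(t,s)=(t,\ t^{h_i},\ s,\ s^{h_i},\ 0,\dots,0)\in\mathbb F^{m_i},$$
and let $\gamma_i$ be the constant curve with value $e_i(p_{i-1})$. For every $i$ we have $y(\gamma_i(t))=0$. The *surface* and the *point* of level $i$ are
$$\sigma_i(t,s)=\gamma_i(t)+Z_i(t)(u_i+sv_i),\qquad x_i=\sigma_i(p_i).$$

Group the coordinates of $\omega$ as $\xi_i=(p_{i-1},u_i,v_i)$ for $0\le i<L$, and $\xi_L=p_{L-1}$. Then $\xi_i$ determines $\sigma_i$, and $(\xi_i,\xi_{i+1})$ determines $x_i$. The *views* are
$$V_i=(\xi_0,\dots,\xi_{i-1},x_i)\quad(0\le i<L),\qquad V_L=(\xi_0,\dots,\xi_{L-1}).$$
Note that $V_{i+2}$ determines $V_i$.

**Claim 2.** *Let $0\le i<L$.*

1. *The point $x_i$ is uniform and independent of $\xi_0,\dots,\xi_{i-1}$. Given $V_i$, the coordinates $p_{i-1},v_i,p_i$ are uniform and independent.*
2. *Given $V_{i+1}$, the surface $\sigma_i$ is fixed and $p_i$ is uniform.*

*Proof.* Once $\xi_0,\dots,\xi_{i-1},p_{i-1},v_i,p_i$ are fixed, the map $u_i\mapsto x_i$ is a bijection. This gives the first assertion. For $i+1<L$, the second follows from the first at level $i+1$. For $i+1=L$ it is immediate. ∎

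**Demand Pairs.** There are two *sides*: side $0$ holds the sources and side $1$ holds the sinks. Each side has one terminal $(\omega,\rho)$ for every question $\omega$ and every sequence of *entries* $\rho=(\rho_0,\dots,\rho_{L-1})\in\mathcal R^L$. So each side has $K=|\Omega|R^L$ terminals. Since $N\le g^{\log\log N}$, we have
$$\max\{g,N\}\le q^{m_0}\le K\le g^{O(\log\log N)}.$$

Consider a source $(\omega,\rho^0)$ and a sink $(\omega,\rho^1)$ with the same question. Their *answers* and their *final polynomial* are
$$a_i=\rho_i^{\,i\bmod2}\big(y(x_i)\big)\quad(0\le i<L),\qquad\psi=\rho_{L-1}^{\,L\bmod2}.$$
Starting from $I_0$, define field elements $I_1,\dots,I_L$, also regarded as constant polynomials, by
$$a_i=I_i(t_i)+Z_i(t_i)\,I_{i+1}.\tag{1}$$
The two terminals form a demand pair if and only if
$$t_{L-1}\,I_L=\psi(t_{L-1},\ t_{L-1}s_{L-1}).\tag{2}$$
There are no other demand pairs.

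For such a source and sink, we say that a polynomial $Q$ on $\mathbb F^{m_i}$ *meets requirement $i$* if $Q(\gamma_i(t))=I_i(t)$ at every root $t$ of $Z_i$. Requirement $0$ says that $Q$ satisfies the conjunction $p_{-1}$. For $i\ge1$, requirement $i$ says that $Q(e_i(p_{i-1}))=I_i$.

**Clusters.** For $0\le i\le L$, a *level-$i$ cluster* is a class of the terminals on side $i\bmod2$ that agree on the view $V_i$ and on all entries with index at most $i$.

For $i\le L-2$, a level-$i$ cluster is a union of level-$(i+2)$ clusters, which are its *children*. The children of a cluster of level $L-1$ or $L$ are its terminals. For $i<L$, a level-$i$ cluster determines $x_i$ and $a_i$, which we call its point and its answer.

**Positions.** A *position* is a sequence
$$(r_0,\xi_0,r_1,\xi_1,\dots,r_{L-1},\xi_{L-1},\xi_L),$$
where the $\xi_i$ form a question and $r_i\in\mathcal R$. There are $K$ positions, and we order them lexicographically. A *level-$i$ block* is an interval of positions obtained by fixing all coordinates that precede $\xi_i$. Let $M_i$ be its length, so that $M_0\ge\dots\ge M_L$.

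By Claim 2, for $i<L$,
$$\text{there are }q^{m_i}K/M_i\text{ level-}i\text{ clusters, each with }M_i/q^{m_i}\text{ terminals.}\tag{3}$$
A level-$L$ cluster has $M_L$ terminals.

## 5 The Layout

We place every level-$i$ cluster in a rectangle whose sides are not much longer than $M_i$. This is enough room for the paths of one block to pass through it.

### 5.1 Placing the Terminals

Divide each level-$i$ block into equal intervals, called *slots*, and assign the children of each level-$i$ cluster to slots as follows. A slot is named by coordinates from $\xi_i$ onward, so the assignment makes sense in any level-$i$ block.

- If $i\le L-3$, a slot fixes $(\xi_i,r_{i+1},\xi_{i+1})$. A child is assigned using $\xi_i$ and $\xi_{i+1}$ from its view, with its entry of index $i+1$ in the role of $r_{i+1}$. A slot receives at most $q^{m_{i+2}}R$ children, and there are at least $q^{2m_{i+1}}R$ slots.
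- If $i=L-2$, a slot fixes $\xi_{L-2}$, which is part of the child's view. A child in a given slot is determined by $\xi_{L-1}$ and its last entry. So a slot receives at most $q^{14}R=q^{244}$ children, and there are at least $q^{2m_{L-2}}=q^{244}$ slots.
- If $i\in\{L-1,L\}$, a slot is a single position, named by $(\xi_i,\dots,\xi_L)$. A terminal is assigned according to its question, and a slot receives at most one terminal.

In every case, no slot receives more children than there are slots.

We build the rectangles bottom-up. A terminal is a $1\times1$ rectangle. Consider a level-$i$ cluster with $S$ slots of length $T=M_i/S$, whose children have rectangles of width $w$ and height $H$. Its rectangle consists of $S$ vertical strips, one per slot and in the same order. Each strip has width $w+2T$ and height $(S+1)(H+w+2T+2)$.

The rectangles of the children assigned to a slot are stacked in the middle $w$ columns of its strip. This leaves a *margin* of $T$ columns on each side. Above, between and below the children we leave *gaps* of at least $w+2T+2$ rows.

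If $w,H\le\beta T$ with $\beta\ge1$, then both sides of the new rectangle are at most $12\beta M_i$. Since $T\ge M_{i+2}$ for $i\le L-2$, induction bounds the sides of every level-$i$ rectangle by $12^LM_i$.

Treat the set of all sources as a root whose children are the level-$0$ clusters. It has a single slot of length $T=K$, and its strip is as tall as needed. Do the same for the sinks and the level-$1$ clusters, but turn the result upside down. Put the source rectangle above the sink rectangle with $K$ rows between them, and extend the picture to a square grid. This is the NDP instance.

For the EDP instance, take the wall that contracts to this grid. Each terminal becomes the left vertex of its contracted edge. Both instances are built in time $K^{O(1)}$.

The wall is a subgraph of a grid of twice the width. Since $3\cdot12^L\le g$, both grids have the following property.

> **(P)** For each $0\le i<L$, the clusters of levels $i$ and $i+1$ lie in pairwise disjoint rectangles. Each has at least two rows and two columns, and its width plus its height is at most $gM_i$.

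### 5.2 Routing a Yes-Instance

A *numbering* consists of a bijection from the positions to the sources and a bijection from the positions to the sinks. It is *proper* if, for every $i$ and every level-$i$ cluster:

- the positions of its terminals lie in one level-$i$ block, called its *window*; and
- the positions of each child lie in the slot of this window to which the child is assigned.

The window of a terminal is its own position, and the window of a root consists of all positions. In a proper numbering, the whole window of a child lies in its slot.

**Lemma 2.** *For every proper numbering, the grid contains $K$ node-disjoint paths that join each source to the sink with the same position.*

*Proof.* We prove the following statement by induction, for every terminal, cluster or root $C$ on the source side. Let $J$ be any set of positions in the window of $C$ that do not belong to terminals of $C$. Then the rectangle of $C$ contains node-disjoint paths of two kinds: one from the top row to the bottom row for each position in $J$, and one from each terminal of $C$ to the bottom row. Moreover, the starting points of the paths of the first kind are ordered by position, and so are the bottom endpoints of all the paths.

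The statement is trivial for a terminal. Otherwise, treat each strip separately, from top to bottom. Call a position of its slot *live* if it lies in $J$ or belongs to a child that has already been passed. At the next child $C'$:

- live positions that precede the window of $C'$ run down the left margin, in order;
- live positions that follow this window run down the right margin, in order;
- live positions inside this window pass through the rectangle of $C'$, by the induction hypothesis.

There are at most $T$ live positions, so the margins suffice. Just above and just below $C'$, the paths are ordered by position. Claim 1 joins them across each gap. This completes the induction.

Apply the statement with $J=\emptyset$ to the source root and, symmetrically, to the sink root. Then join the two ordered families by Claim 1. ∎

**Lemma 3.** *If $\mathrm{val}(\Psi)\ge1/g$, then there is a proper numbering in which at least $K/(2g)$ positions receive a demand pair.*

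*Proof.* Fix an assignment that satisfies at least a $1/g$ fraction of $\Psi$. Extend it to a polynomial $f_0^\circ$ in the first $m_0-2$ coordinates, of degree less than $h_0$ in each. For a given position, define the following polynomials recursively.

- Let $f_i(x)=f_i^\circ(x)+r_i(y(x))$.
- Let $G_i(t,s)$ be the quotient of $f_i(\sigma_i(t,s))$ on division by $Z_i(t)$.
- For $i+1<L$, let $f_{i+1}^\circ$ be the polynomial in the first four coordinates, of degree less than $h_{i+1}$ in each, with $f_{i+1}^\circ(e_{i+1}(t,s))=G_i(t,s)$.

The last polynomial is obtained by writing exponents in base $h_{i+1}$. It exists if $G_i$ has degree less than $h_{i+1}^2$ in each variable. For $i=0$ this holds because $\deg G_0\le(\ell+1)m_0h_0=h_1$. For $i\ge1$, the degree of $G_i$ in each variable is at most $\deg f_i\le4(h_i-1)<h_{i+1}^2$. In particular, $\deg f_{L-1}\le20$. Note that $f_i^\circ$ depends only on the coordinates of the position that precede $r_i$.

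*The numbering.* For each point $x$ with $y(x)\ne0$, fix a linear form $\lambda_x\in\mathcal R$ with $\lambda_x(y(x))=1$. If $y(x)=0$, let $\lambda_x=0$. The source and the sink of a position both receive its question. Their entries are as follows.

- On side $i\bmod2$, entry $i$ is $r_i+f_i^\circ(x_i)\lambda_{x_i}$.
- On the other side, entry $i$ is $r_i$, for $i\le L-2$.
- On side $L\bmod2$, entry $L-1$ is
$$\psi(\alpha,\beta)=f_{L-1}(\gamma_{L-1}+\alpha u_{L-1}+\beta v_{L-1})-f_{L-1}(\gamma_{L-1})$$
if $y(u_{L-1})$ and $y(v_{L-1})$ are linearly independent. Otherwise it is $r_{L-1}$.

The displayed polynomial lies in $\mathcal R$. It equals $r_{L-1}\big(\alpha y(u_{L-1})+\beta y(v_{L-1})\big)$ plus a term that does not depend on $r_{L-1}$. So in all cases, entry $j$ is a bijective function of $r_j$ once the question and $r_0,\dots,r_{j-1}$ are fixed. We have therefore defined a numbering.

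On side $i\bmod2$, the entries with index at most $i$ depend on the question only through $V_i$. Hence a level-$i$ cluster determines every $r_j$ with $j\le i$, and its positions lie in one level-$i$ block. For $i\le L-3$, entry $i+1$ on this side equals $r_{i+1}$. The other coordinates that name a slot come from the question. So every child lies in its assigned slot, and the numbering is proper.

*The demand pairs.* Suppose that the assignment satisfies $p_{-1}$, that all $y(x_i)$ are nonzero, and that $y(u_{L-1}),y(v_{L-1})$ are independent. This holds for a fraction of at least $1/g-(L+2)/q\ge1/(2g)$ of the positions. For such a position, $a_i=f_i(x_i)$ for every $i$.

The polynomial $f_0$ meets requirement $0$. Suppose that $f_i$ meets requirement $i$. Since $\sigma_i\equiv\gamma_i$ modulo $Z_i$, we have $f_i\circ\sigma_i=I_i+Z_iG_i$. Comparing with (1) gives $I_{i+1}=G_i(p_i)$. For $i+1<L$, this says that $f_{i+1}$ meets requirement $i+1$. At the last level we obtain
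$$t_{L-1}I_L=f_{L-1}(x_{L-1})-f_{L-1}(\gamma_{L-1})=\psi(t_{L-1},t_{L-1}s_{L-1}),$$
which is (2). ∎

No-instances are handled by the next theorem, which we prove in Section 6.

**Theorem 7.** *Suppose that $\mathrm{val}(\Psi)\le g^{-A}$, and that the terminals are distinct vertices of a grid with Property (P). Then at most $(6L+1)K/g^3$ demand pairs can be routed on node-disjoint paths.*

*Proof of Theorem 6.* If $\varphi$ is satisfiable, Lemmas 2 and 3 route at least $K/(2g)$ pairs on node-disjoint paths in the grid. These paths lift to node-disjoint paths in the wall.

If $\varphi$ is unsatisfiable, Theorem 7 bounds the optimum in the grid. Consider edge-disjoint paths in the wall. Degrees are at most $3$, so a vertex lies on at most three paths, and a vertex shared by two paths is an endpoint of one of them. The intersection graph of the paths thus has an orientation with out-degrees at most $4$, and so it is $9$-colorable. Each color class is a node-disjoint routing in the wider grid. Hence $\mathsf{OPT}\le9(6L+1)K/g^3<K/(2g^2)$. ∎

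## 6 Proof of Theorem 7

Fix a node-disjoint routing. In this section, a *path* always means one of its paths. Each path has a question, answers $a_i$, polynomials $I_i$, and one cluster of each level. Every terminal is an endpoint of at most one path, and each side has $K$ terminals. This gives our basic counting rule.

> **(C)** Fix a level $j$. For each level-$j$ cluster, choose a set of questions whose probability, conditioned on the view of the cluster, is at most $\epsilon$. Then at most $\epsilon K$ paths have their question in the set chosen for their own level-$j$ cluster.

The chosen sets may depend on the routing in any way.

The proof has three steps. We first partition the clusters into pieces. We then extract a short list of polynomials from each piece. Finally, working back from the last level, we show that almost every path is accounted for by these lists.

### 6.1 Step 1: Partitioning the Clusters

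This step adapts the crossing-number argument of [CKN18]. The passage from drawings to separators is as in [PSS96].

**Lemma 4.** *For each $0\le i<L$, the clusters of levels $i$ and $i+1$ can be partitioned into sets, called $i$-pieces, such that:*

- *each $i$-piece contains at most $g^8q^{m_i}$ level-$i$ clusters; and*
- *for all but at most $K/g^3$ paths, the level-$i$ cluster and the level-$(i+1)$ cluster lie in the same $i$-piece.*

*Proof.* Choose a *center* in general position inside the rectangle of each of these clusters. Extend every path at both ends by straight segments to the centers of its two clusters. By (P), two segments meet only at a common center, and each segment crosses at most $gM_i$ grid edges. The paths are disjoint, so the drawing has at most $2gM_iK$ crossings.

Form a planar graph whose vertices are the centers and the crossings, and subdivide each edge twice to make it simple. A center has degree at most $M_i$, and the degrees of the centers sum to at most $2K$. So the sum of all squared degrees is $O(gM_iK)$.

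Give weight $1$ to the centers of level $i$, and weight $0$ to all other vertices. In each round, apply Theorem 3 to every component of weight more than $g^8q^{m_i}$. By (3), there are at most $K/(g^8M_i)$ such components. By the Cauchy–Schwarz inequality, one round deletes
$$O\left(\sqrt{\frac K{g^8M_i}\cdot gM_iK}\right)=O(K/g^{3.5})$$
edges. There are $O(\log K)=g^{o(1)}$ rounds, and each deleted edge belongs to a single extended path. The final components define the pieces. ∎

A path is *uncut at level $i$* if its clusters of levels $i$ and $i+1$ lie in the same $i$-piece. We call this the $i$-piece of the path. The next claim shows that few paths can use a sparse set of points within their pieces.

**Claim 3.** *For each $i$-piece $P$, let $X(P)\subseteq\mathbb F^{m_i}$ have density at most $g^{-7}$. Then at most $K/g^3$ paths are uncut at level $i$ and have $x_i\in X(P)$ for their $i$-piece $P$.*

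*Proof.* Let $\eta=\sqrt{g^{-7}+1/q}$. Let $\mu(P,\sigma_i)$ be the fraction of the pairs $(t,s)$ with $Z_i(t)\ne0$ for which $\sigma_i(t,s)\in X(P)$.

A level-$(i+1)$ cluster determines both $P$ and $\sigma_i$, and it leaves $p_i$ uniform. By (C), at most $\eta K$ of the paths in question have $\mu(P,\sigma_i)\le\eta$.

A level-$i$ cluster also determines $P$. We can write
$$\sigma_i(t,s)=\gamma_i(t)+Z_i(t)\left(\frac{x_i-\gamma_i(t_i)}{Z_i(t_i)}+(s-s_i)v_i\right).$$
Given $V_i$, $p_{i-1}$ and $p_i$, the vector $v_i$ is uniform. So this point is uniform whenever $Z_i(t)\ne0$ and $s\ne s_i$. It follows that $\mathbf E[\mu(P,\sigma_i)\mid V_i]\le\eta^2$. By Markov's inequality and (C), at most $\eta K$ paths have $\mu(P,\sigma_i)>\eta$. Finally, $2\eta\le g^{-3}$. ∎

### 6.2 Step 2: Decoding the Pieces

An $i$-piece is *large* if it contains at least $g^{-7}q^{m_i}$ level-$i$ clusters. By (3), there are at most $g^7K/M_i$ large $i$-pieces.

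For a large piece $P$, let $X(P)$ contain every $x$ that is the point of more than $g^{15}$ of its level-$i$ clusters. For any other piece, let $X(P)$ contain the points of all its level-$i$ clusters. In both cases $X(P)$ has density at most $g^{-7}$; in the first case this follows from Lemma 4.

Let $E(P)$ be the set of point-answer pairs $(x,a)$ of the level-$i$ clusters in $P$ with $x\notin X(P)$. It has at most $g^{15}$ pairs for each $x$. Apply Lemma 1 with degree $d_i$, obtaining a list $\mathcal L(P)$ and a remainder $E'(P)$.

Let $Y(P)$ be the set of points at which two distinct polynomials of $\mathcal L(P)$ agree. By the Schwartz–Zippel lemma, its density is at most $g^{2A_0}d_i/q\le g^{-7}$.

**Definition 1.** A path is *regular* if, for every $0\le i<L$, it is uncut at level $i$, and its $i$-piece $P$ satisfies $x_i\notin X(P)\cup Y(P)$.

By Lemma 4 and two applications of Claim 3 per level, at most $3LK/g^3$ paths are not regular. The $i$-piece $P$ of a regular path is large, and $(x_i,a_i)\in E(P)$.

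The polynomial $I_i$ depends on answers from both sides. We need to know that one side nearly determines it.

**Claim 4.** *Let $0\le i<L$. Among the regular paths with a given level-$(i+1)$ cluster, $I_i$ takes at most $g^{15}$ values.*

*Proof.* By (1), $I_i$ is determined by $p_{-1},\dots,p_{i-1}$ and $a_0,\dots,a_{i-1}$. The given cluster determines all these $p_j$, and also $a_{i-1},a_{i-3},\dots$. This suffices when $i\le1$.

For $i\ge2$, the remaining answers are determined by the level-$(i-2)$ cluster of the path. The given cluster determines $x_{i-2}$. It also lies in a single level-$(i-1)$ cluster, and so it determines the $(i-2)$-piece of each of its regular paths. By regularity, this piece contains at most $g^{15}$ level-$(i-2)$ clusters with point $x_{i-2}$. ∎

### 6.3 Step 3: Explaining the Paths

**Definition 2.** A regular path with $i$-piece $P$ is *explained at level $i$* if some $Q\in\mathcal L(P)$ meets requirement $i$ and has $Q(x_i)=a_i$. By convention, every regular path is explained at level $L$.

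**Lemma 5.** *For each $0\le i<L$, at most $3K/g^3$ paths are explained at level $i+1$ but not at level $i$.*

*Proof.* Consider only regular paths that are explained at level $i+1$. Let $C$ be the level-$(i+1)$ cluster of such a path. We attach a single bivariate polynomial $G_C$ to $C$.

If $i+1=L$, then $C$ determines $\psi$, and we let $G_C(t,s)=\psi(t,ts)/t$. Otherwise, let $P'$ be the $(i+1)$-piece containing $C$. Since $x_{i+1}\notin Y(P')$, exactly one polynomial $Q_C\in\mathcal L(P')$ has $Q_C(x_{i+1})=a_{i+1}$. We let $G_C=Q_C\circ e_{i+1}$. This uniqueness is what keeps the list sizes from compounding.

In both cases, every path under consideration with cluster $C$ has $G_C(p_i)=I_{i+1}$, by (2) or by requirement $i+1$. By (1), the polynomial
$$B(t,s)=I_i(t)+Z_i(t)G_C(t,s)$$
satisfies $B(p_i)=a_i$. Its degree is at most $d_i$. By Claim 4, it belongs to a set $\mathcal B(C)$ of at most $g^{15}$ polynomials.

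Let $P$ be the $i$-piece containing $C$. Suppose that the path is not explained at level $i$. Since $(x_i,a_i)\in E(P)$, one of three cases occurs.

**Case 1: $Q(x_i)=a_i$ for some $Q\in\mathcal L(P)$.** If $Q\circ\sigma_i=B$, then substituting the roots of $Z_i$ shows that $Q$ meets requirement $i$, and the path is explained. So these two polynomials are distinct. They agree at $p_i$, and their degrees are at most $(\ell+1)d_i\le g^4$.

The cluster $C$ fixes $\sigma_i$, $\mathcal L(P)$ and $\mathcal B(C)$. Given its view, $p_i$ is uniform over at least $q^2/2$ pairs. By the Schwartz–Zippel lemma and (C), the number of paths in this case is at most
$$g^{A_0}\cdot g^{15}\cdot\frac{2g^4}q\cdot K\le K/g^3.$$

**Case 2: $(x_i,a_i)\in E'(P)$, and $(x_i,v_i)$ is not rich for $E'(P)$.** The map $s\mapsto\sigma_i(t_i,s)$ is an invertible affine reparametrization of $s\mapsto x_i+sv_i$. Hence the set
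$$\{s:(\sigma_i(t_i,s),B(t_i,s))\in E'(P)\}$$
has fewer than $g^{-25}q$ elements. It contains $s_i$. The set is determined by $C$, $B$ and $t_i$, while $s_i$ is uniform given $t_i$ and the view of $C$. By a union bound over $\mathcal B(C)$ and by (C), this case has at most $g^{15}g^{-25}K$ paths.

**Case 3: $(x_i,v_i)$ is rich for $E'(P)$.** Here we count terminals on side $i\bmod2$. Fix a large piece $P$. For each $x\notin X(P)$, it has at most $g^{15}$ level-$i$ clusters with point $x$. Each of them has $M_i/q^{m_i}$ terminals, over which $v_i$ is uniform. So the number of paths of $P$ in this case is at most
$$g^{15}\,\frac{M_i}{q^{m_i}}\sum_x\Pr_v\big[(x,v)\text{ is rich for }E'(P)\big]\le g^{-10}M_i,$$
by Lemma 1. Summing over the at most $g^7K/M_i$ large pieces gives $K/g^3$. ∎

It remains to count the paths that are explained at level $0$. A polynomial $Q$ on $\mathbb F^{m_0}$ defines a Boolean assignment, in which a variable is true exactly when $Q$ equals $1$ at it. If $Q$ meets requirement $0$, then this assignment satisfies $p_{-1}$.

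A level-$0$ cluster determines the list of its $0$-piece, and it leaves $p_{-1}$ uniform. By (C), at most $g^{A_0}\,\mathrm{val}(\Psi)\,K\le K/g^3$ paths are explained at level $0$. Every other path is either not regular or is counted in Lemma 5 for some $i$. The total is at most
$$K/g^3+3LK/g^3+3LK/g^3=(6L+1)K/g^3.$$
This proves Theorem 7. ∎

## References

- [ACG+10] M. Andrews, J. Chuzhoy, V. Guruswami, S. Khanna, K. Talwar, L. Zhang. Inapproximability of edge-disjoint paths and low congestion routing on undirected graphs. *Combinatorica* 30, 2010.
- [AFWZ95] N. Alon, U. Feige, A. Wigderson, D. Zuckerman. Derandomized graph products. *Computational Complexity* 5, 1995.
- [And10] M. Andrews. Approximation algorithms for the edge-disjoint paths problem via Raecke decompositions. FOCS 2010.
- [AS03] S. Arora, M. Sudan. Improved low-degree testing and its applications. *Combinatorica* 23, 2003.
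- [Chu12] J. Chuzhoy. Routing in undirected graphs with constant congestion. STOC 2012. arXiv:1107.2554.
- [CKN17] J. Chuzhoy, D. H. K. Kim, R. Nimavat. New hardness results for routing on disjoint paths. STOC 2017.
- [CKN18] J. Chuzhoy, D. H. K. Kim, R. Nimavat. Almost polynomial hardness of node-disjoint paths in grids. STOC 2018. arXiv:1711.01980.
- [CKS06] C. Chekuri, S. Khanna, F. B. Shepherd. An $O(\sqrt n)$ approximation and integrality gap for disjoint paths and unsplittable flow. *Theory of Computing* 2, 2006.
- [CL12] J. Chuzhoy, S. Li. A polylogarithmic approximation algorithm for edge-disjoint paths with congestion 2. FOCS 2012. arXiv:1208.1272.
- [DFKRS11] I. Dinur, E. Fischer, G. Kindler, R. Raz, S. Safra. PCP characterizations of NP: toward a polynomially-small error-probability. *Computational Complexity* 20, 2011.
- [DHK15] I. Dinur, P. Harsha, G. Kindler. Polynomially low error PCPs with polyloglog $n$ queries via modular composition. STOC 2015.
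- [DS14] I. Dinur, D. Steurer. Analytical approach to parallel repetition. STOC 2014.
- [FK98] U. Feige, J. Kilian. Zero knowledge and the chromatic number. *J. Comput. Syst. Sci.* 57, 1998.
- [GM90] H. Gazit, G. L. Miller. Planar separators and the Euclidean norm. SIGAL 1990.
- [GVY97] N. Garg, V. V. Vazirani, M. Yannakakis. Primal-dual approximation algorithms for integral flow and multicut in trees. *Algorithmica* 18, 1997.
- [HLW06] S. Hoory, N. Linial, A. Wigderson. Expander graphs and their applications. *Bull. AMS* 43, 2006.
- [MR10] D. Moshkovitz, R. Raz. Two-query PCP with subconstant error. *J. ACM* 57, 2010.
- [PSS96] J. Pach, F. Shahrokhi, M. Szegedy. Applications of the crossing number. *Algorithmica* 16, 1996.
- [RS95] N. Robertson, P. D. Seymour. Graph minors XIII: the disjoint paths problem. *J. Combin. Theory Ser. B* 63, 1995.
- [ST00] A. Samorodnitsky, L. Trevisan. A PCP characterization of NP with optimal amortized query complexity. STOC 2000.

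## A Proof of Theorem 4

We use two published results.

First, by [ST00], for every fixed $j$ and $\epsilon>0$, 3SAT has a non-adaptive PCP verifier that uses $O(\log N)$ random bits and reads $j^2+2j$ proof bits. For each random string it accepts at most $4^j$ answer patterns. Its completeness is at least $1-\epsilon$, and its soundness error is at most $2^{-j^2}+\epsilon$.

Second, consider a regular graph whose nontrivial normalized eigenvalues have absolute value at most $\lambda$, and a vertex set of density $\mu$. A $\tau$-step random walk from a uniform vertex stays in the set with probability at most $(\mu+\lambda)^\tau$. If $\mu>6\lambda$, this probability is at least $\mu(\mu-2\lambda)^\tau$. See [AFWZ95] and [HLW06, Section 3].

Let $\epsilon=2^{-j^2}$ and $\zeta=4^{-j-1}$, where the constant $j$ is large enough that $2\epsilon\le\zeta^{6A+1}$. Write one conjunction for each random string and each pattern that it accepts. Add contradictory conjunctions until every string has exactly $4^j$. Then add more, at most doubling the total, until the total is a perfect square. The resulting multiset has value at least $\zeta$ if $\varphi$ is satisfiable, and at most $\zeta^{6A+1}$ otherwise.

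Put a constant-degree expander with $\lambda\le\zeta^{6A+1}/7$ on these conjunctions. A power of the Margulis graph will do [HLW06]. Let $\tau=\lfloor\log g/(3\log(1/\zeta))\rfloor$. For each $\tau$-step walk, add to $\Psi$ the concatenation of the conjunctions that it visits. Repeat literals to make all lengths equal.

If $\varphi$ is satisfiable, then $\mathrm{val}(\Psi)\ge\zeta(\zeta/2)^\tau\ge\zeta^{3\tau}\ge1/g$. Otherwise, $\mathrm{val}(\Psi)\le(2\zeta^{6A+1})^\tau\le\zeta^{6A\tau}\le g^{-A}$. The size and length bounds follow from $\tau=O(\log g)$. ∎

## B Proof of Lemma 1

Let $\delta=g^{-65}/2$, $\theta=\delta^{c_0}/(2c_0)$ and $\Lambda=\lceil3g^{15}/\theta\rceil$. Choose the constant $A_0$ so that, for all large $g$ and all allowed $m$ and $d$,
$$g^{A_0}\ge\max\big\{(2md/\delta)^{c_0},\ \Lambda^2d,\ (d+1)/\theta\big\}.$$

Let $\mathcal L$ consist of all polynomials of degree at most $d$ whose graph has at least $\theta q^m$ points in $E$. Two such graphs share at most $dq^{m-1}$ points. By inclusion–exclusion, any $\Lambda$ of them would cover at least $(\Lambda\theta-\Lambda^2d/q)q^m>g^{15}q^m$ points of $E$. This is impossible, so $|\mathcal L|<\Lambda\le g^{A_0}$.

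Suppose that more than a $g^{-25}$ fraction of the pairs $(x,v)$ is rich for $E'$. Discarding the pairs with $v=0$, we find that at least a $g^{-25}/2$ fraction of all lines is rich. Assign to each such line a polynomial that witnesses this, and assign arbitrary polynomials of degree at most $d$ to the other lines.

Define a random function $f$ as follows. If the set $\{a:(x,a)\in E'\}$ is nonempty, choose $f(x)$ uniformly from it. Otherwise, let $f(x)$ be the $(d+1)$-st power of the first coordinate of $x$. The expected agreement between $f$ and the lines is at least $(g^{-25}/2)\cdot g^{-25}\cdot g^{-15}=\delta$. Fix an $f$ that achieves it.

By Theorem 5, some polynomial $Q$ of degree at most $d$ agrees with $f$ on at least a $2\theta$ fraction of the points. It agrees with the $(d+1)$-st power of the first coordinate on at most a $(d+1)/q\le\theta$ fraction. So its graph has at least $\theta q^m$ points in $E'\subseteq E$. Then $Q\in\mathcal L$, and its graph is disjoint from $E'$, a contradiction. ∎

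## C Table of Parameters

| Parameter | Value | Role |
|---|---|---|
| $N$ | | Size of the 3SAT formula |
| $g$ | between $2^{\log N/\log\log N}$ and $2^N$ | Hardness gap |
| $A$ | $2A_0+30$ | No-instances have $\mathrm{val}(\Psi)\le g^{-A}$ |
| $q$ | a prime in $[g^A,2g^A]$ | Field size |
| $\ell$ | $O(\log g)$ | Length of a conjunction |
| $L$ | $O(\log\log N)$ | Number of rounds |
| $m_0,\dots,m_{L-1}$ | $O(\log\log N),122,\dots,122,6$ | Dimensions |
| $h_i$ | $h_{i+1}=2\lceil\sqrt{h_i}\rceil$ for $i\ge1$ | Bases for degree reduction |
| $d_i$ | at most $g^3$ | Degrees of decoded polynomials |
| $R$ | $q^{230}$ | Number of masks per level |
| $K$ | $g^{O(\log\log N)}$ | Number of sources, of sinks, and of positions |
| $M_i$ | at most $K$ | Length of a level-$i$ block |
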